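\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Max}{\operatorname{Max}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Symplectic embeddings of products into polydisks and rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cristofaro-Gardiner and Hind showed that the Fibonacci staircase survives stabilization, and McDuff and Siegel completed the solution of the stabilized ellipsoid embedding problem for the ball. We solve this problem for every four-dimensional polydisk, and for every closed rational symplectic four-manifold with $c_1\cdot[\omega]>0$. In all these cases, rational curves with one prescribed cusp give a complete set of obstructions.
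\end{abstract}

\section{Introduction.}

Embeddings of four-dimensional ellipsoids are by now well understood. Much less is known once domain and target are both multiplied by $\C^N$. To describe the problem, write
\[
E(a_1,\dots,a_n)=\Big\{\sum_j \frac{\pi|z_j|^2}{a_j}\le 1\Big\},\qquad
P(1,b)=\{\pi|z_1|^2\le 1,\ \pi|z_2|^2\le b\},
\]
and let $\lambda E$ denote the ellipsoid $E$ with all areas multiplied by $\lambda$. For a symplectic four-manifold $(M,\omega)$ and $a\ge1$, put
\[
c^N_M(a)=\inf\{1/\lambda \mid \lambda E(1,a)\times\C^N \text{ embeds symplectically in } M\times \C^N\}.
\]
McDuff and Schlenk \cite{ms} computed $c^0_B$ for the ball $B=E(1,1)$. It is an infinite staircase on $[1,\tau^4]$, where $\tau$ is the golden ratio. The stabilized function is also known.

\begin{theorem}[\cite{cgh,hind,sesqui}]\label{ball}
If $N\ge1$, then $c_B^N(a)=c_B^0(a)$ for $a\le\tau^4$, and $c_B^N(a)=\frac{3a}{a+1}$ for $a\ge\tau^4$.
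\end{theorem}

The first range is the theorem of Cristofaro-Gardiner and Hind \cite{cgh}. In the second range the embeddings are due to Hind \cite{hind}, building on Guth \cite{guth}. The obstructions there are due to McDuff and Siegel \cite{sesqui}, after special cases in \cite{hk,ghost,remark}.

McDuff and Siegel also treat the monotone forms on $S^2\times S^2$ and on $\C P^2$ blown up at most three times. For the other monotone del Pezzo surfaces they prove a lower bound, and leave the matching embeddings open. For non-monotone targets the known results are partial. The closest is that of Cristofaro-Gardiner, Hind and Siegel \cite{chs}, who show that $c^N_{P(1,b)}(a)$ lies on the folding curve $\frac{2a}{a+2b-1}$ of \cite{cfs} when $a\ge 2b-1$ is an odd integer, and who compute the function for small $a$.

The obstructions in \cite{sesqui} come from the following curves. Let $p,q$ be coprime positive integers. By a {\em $(p,q)$-curve} we mean what is called in \cite{super} an index zero rational sesquicuspidal symplectic curve. This is a symplectic sphere $C$ with $c_1(C)=p+q$, which has one point modelled on $\{x^q=y^p\}$ and is otherwise immersed with positive double points. Our main theorem says that there are no other obstructions.

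\begin{theorem}\label{main}
Let $(M,\omega)$ be a closed rational symplectic four-manifold with $c_1\cdot[\omega]>0$. For all $N\ge1$ and $a\ge1$,
\[
c^N_M(a)=\sup\Big\{\frac{\min(p,qa)}{\omega(C)}\ \Big|\ C\subset M \text{ is a $(p,q)$-curve for some } p,q\Big\}.
\]
Moreover, for every real $b\ge1$ we have $c^N_{P(1,b)}=c^N_{S^2(1)\times S^2(b)}$.
\end{theorem}

The hypothesis holds for all closed toric four-manifolds, and for all symplectic forms on del Pezzo surfaces.

We deduce Theorem \ref{main} from a more precise statement. Let $X$ be a smooth projective rational surface with a K\"ahler form $\omega$. Let $D\subset X$ be an irreducible anticanonical curve with a node $o$, and choose coordinates at $o$ with $D=\{xy=0\}$. For a curve $C$ set
\[
\nu(C)=\min\{ai+j\mid x^iy^j \text{ occurs in the equation of $C$ at $o$}\}.
\]
Equivalently, $\nu(C)$ is the sum of $\min(\ord x,\,a\ord y)$ over the branches of $C$ at $o$. Extend $\nu$ linearly, and let
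\[
\hat\nu(a)=\sup\{\nu(G)\mid G \text{ is an effective $\R$-divisor in the class }[\omega]\}.
\]
For the plane, this invariant was studied in \cite{dhkrs}.

Following \cite{stairs}, call an irreducible rational curve $C$ {\em well-placed} if it meets $D$ only at $o$, and has a single branch there, whose orders $(p,q)=(\ord x,\ord y)$ are coprime. Then $\nu(C)=\min(p,qa)$, and $C$ can be perturbed to a $(p,q)$-curve. Call $C$ {\em unicuspidal} if in addition it is smooth away from $o$.

\begin{theorem}\label{kahler}
Let $D_\infty\subset X$ be any curve, possibly reducible or empty, with $o\notin D_\infty$. For all $N\ge1$ and $a\ge1$,
\[
c^N_{X\setminus D_\infty}(a)=c^N_X(a)=\sup_{C\text{ well-placed}}\frac{\nu(C)}{\omega(C)}
=\max\Big\{\frac{a}{\hat\nu(a)},\ \sup_{C\text{ unicuspidal}}\frac{\nu(C)}{\omega(C)}\Big\}.
\]
\end{theorem}

Thus the answer has the shape of the four-dimensional one, with the volume constraint replaced by $a/\hat\nu(a)$. Here are some cases in which we evaluate it.

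\begin{corollary}\label{explicit}
Let $N\ge1$.
\begin{enumerate}
\item[(a)] If $M$ is a del Pezzo surface with $[\omega]=c_1$, then $c^N_M(a)=\frac a{a+1}$ whenever $\frac{(a+1)^2}{a}\ge c_1^2$. For $c_1^2\le4$ this covers every $a\ge1$.
\item[(b)] Let $k\ge\max(3,b)$ be an integer, let $2k+\frac12\le a\le 2k+2$, and put $m=\min(a,2k+1)$. Then
\[
c^N_{P(1,b)}(a)=\max\Big\{\frac{m}{k+b},\ \frac{2(k-1)a}{(k-b)(a+1)+2(b-1)m}\Big\}.
\]
\item[(c)] If $1\le b\le2$ and $a\ge\tau^4$, then $c^N_{E(1,b)}(a)=\max\big(2,\frac3b\big)\frac{a}{a+1}$.
\end{enumerate}
\end{corollary}

Part (a) supplies the embeddings missing in \cite{sesqui}. Part (b) gives for example $c^N_{P(1,2)}(12)=96/61$. This is smaller than both the folding value $8/5$ and the four-dimensional volume bound $\sqrt3$. So, in contrast to Theorem \ref{ball}, product embeddings and the known foldings are not enough.

We do not settle the problem for general ellipsoid targets. Their toric compactifications usually contain a sphere of square at most $-3$, and then there is no irreducible anticanonical curve. We also leave open the case $c_1\cdot[\omega]\le0$.

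\medskip
\noindent{\bf Sketch of methods.}
\medskip

An ellipsoid embeds in $X$ if a certain class on a weighted blowup is K\"ahler; see \cite{mp}, and \cite{evans} for a recent account. We show that after stabilizing, this class may be allowed to have negative area on $D$. We cut $X$ along a solid torus around a circle in $D$, and lengthen $D$ at the cut. The ellipsoid is found in the resulting manifold by gluing potentials, as in Demailly--P\u{a}un \cite{dp}. The added length can be wound around the loop in $D$ that passes through the node, and the extra factor $\C$ separates the sheets. The idea of winding around a punctured torus and then separating the sheets comes from \cite{guth,hind}.

For the converse we use the minimal model program to reduce, for arbitrary $X$ and $\omega$, to a toric surface blown up twice. There the curves we need are provided by the tropical vertex \cite{gps,gp,reineke}. The use of the tropical vertex to find well-placed curves is due to McDuff and Siegel \cite{sesqui}.

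\medskip
\noindent{\bf Outline of the paper.}
\medskip

Section \ref{curves} produces the curves. Section \ref{product} shows that they obstruct embeddings for every $N$. Section \ref{folding} constructs the embeddings, and section \ref{proofs} assembles the proofs.

\section{Curves in dimension four.}\label{curves}

\subsection{The main proposition}

\begin{proposition}\label{enough}
Suppose that $a$ is rational and is not the square of a rational number. Then the supremum of $\nu(C)/\omega(C)$ over well-placed curves is at least $a/\hat\nu(a)$.
\end{proposition}

\subsection{Blowing up the node}\label{blowup}

Write $a=p_0/q_0$ in lowest terms. Let $Y_0\to X$ be the blowup of $o$ with weights $(p_0,q_0)$ on $(x,y)$. Let $D_0$ be its exceptional curve and $D'$ the proper transform of $D$. Then $-K_{Y_0}=D_0+D'$ and $D_0^2=-1/p_0q_0$. Put
\[
L_\lambda=[\omega]-\lambda p_0D_0,
\]
where we omit pullbacks from the notation. We have $L_\lambda^2=\omega^2-a\lambda^2$. If $\tilde C$ is the proper transform of $C$, then $L_\lambda\cdot\tilde C=\omega(C)-\lambda\nu(C)$. The class $L_\lambda$ is ample for small $\lambda>0$. For $\lambda>0$ it is big exactly when $\lambda<\hat\nu(a)/a$.

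Let $Y$ be a toric resolution of $Y_0$. The reduced preimage $D_Y$ of $D$ is an anticanonical cycle of rational curves, so $(Y,D_Y)$ is a Looijenga pair. We call $D_Y$ the boundary. A {\em corner} blowup is the blowup of a node of the boundary, and an {\em interior} blowup is the blowup of a smooth point of the boundary.

\begin{lemma}\label{negative}
In a Looijenga pair, let $C$ be an irreducible curve with $C^2<0$ which meets the boundary and is not contained in it. Then $C$ is a smooth rational $(-1)$-curve, and has intersection number $1$ with the boundary. In particular, if $C\ne D$ is a curve in $X$ through $o$ whose proper transform in $Y$ has negative square, then $C$ is unicuspidal.
\end{lemma}

\begin{proof}
By adjunction, the intersection number with the boundary is $C^2+2-2p_a(C)$. This gives the first claim. For the second, the proper transform meets just one boundary component, transversally. This component lies over $o$, and $(\ord x,\ord y)$ is the primitive vector of its ray.
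\end{proof}

\subsection{Curves from the Kronecker quiver}

\begin{lemma}\label{poly}
Let $l_1,l_2$ be coprime positive integers. Suppose that either $d=2$ and $l_2=l_1+1$, or $d\ge3$ and $l_1^2+l_2^2<dl_1l_2$. Then there are polynomials $f,g\in\C[z]$ of degrees $l_1,l_2$ with
\[
f\mid g^d-1,\qquad g\mid f^d-1 .
\]
\end{lemma}

\begin{proof}
For $d=2$ take consecutive Chebyshev polynomials of the second kind, which satisfy $U_n^2-1=U_{n-1}U_{n+1}$.

For $d\ge3$ we use the following result. Take the toric surface with rays $(-1,0)$, $(0,-1)$, $(l_1,l_2)$ and corresponding divisors $D_1,D_2,D_{\rm out}$. Blow up $d$ distinct interior points on each of $D_1$ and $D_2$, and remove the three toric fixed points. Then there is a genus zero stable map, relative to $D_{\rm out}$, whose class has intersection number $1$ with $D_{\rm out}$ and $0$ with the proper transforms of $D_1$ and $D_2$. Indeed, the moduli space of stable representations of the $d$-Kronecker quiver with dimension vector $(l_1,l_2)$ is nonempty and has positive Euler characteristic \cite[Prop.~4.15 and \S4.7]{gp}. By theorems of Reineke and Gross--Pandharipande--Siebert \cite[Thms.~1 and 2]{gp}, the total virtual count of such maps is a positive multiple of this number. The count does not depend on the position of the points.

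Put the points at the $d$th roots of unity. No component of the map lies in a toric divisor, since these are no longer complete. Hence the map misses the proper transforms of $D_1$ and $D_2$. Each nonconstant component in the surface must therefore meet $D_{\rm out}$, so there is only one. Parametrize it so that $z=\infty$ maps to $D_{\rm out}$. In torus coordinates it is $z\mapsto(1/f,1/g)$, with $f,g$ of degrees $l_1,l_2$. It misses the proper transforms exactly when the two divisibility conditions hold.
\end{proof}

\subsection{Proof of the proposition}

Choose a rational class $[\omega']$ such that $[\omega']-[\omega]$ and $(1+\epsilon)[\omega]-[\omega']$ are K\"ahler. Passing to $\omega'$ increases all areas, and increases $\hat\nu$ by a factor of at most $1+\epsilon$. So we may assume that $[\omega]$ is rational.

{\em Step 1. The minimal model program.}
The pair $(Y_0,D')$ is purely log terminal, and $K_{Y_0}+D'=-D_0$. We apply the rationality, cone and contraction theorems \cite[Ch.~3]{km}. Increase $\lambda$ until $L_\lambda$ stops being ample, at a rational value $\lambda_1$. Contract an extremal ray on which $L_{\lambda_1}$ vanishes and $D_0$ is positive. If the contraction is birational, push the classes forward and repeat. The curve $D_0$ is never contracted by a birational step.

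We obtain rational numbers $\lambda_1\le\dots\le\lambda_*$ and a birational morphism $Y_0\to Y_*$. Either $Y_*$ has Picard number $1$ and $L_{\lambda_*}$ is trivial on it, or $Y_*$ has Picard number $2$ and is fibered over $\C P^1$ with irreducible fibers, on which $L_{\lambda_*}$ vanishes. On $Y_0$ the class $L_{\lambda_*}$ is a sum of a nef and an effective class, so $\lambda_*\le\hat\nu(a)/a$.

The first contraction is birational. Otherwise $X=\C P^2$ and $\omega^2=a\lambda_1^2$, which would make $a$ a square. Suppose that the first contracted curve is not $D'$. By Lemma \ref{negative} it comes from a well-placed curve $C$. Then $\omega(C)=\lambda_1\nu(C)$, and we are done. So assume that $D'$ is contracted.

Let $F$ be the pullback to $Y$ of an ample class on $Y_*$ in the first case, and of the fiber class in the second. Then $F$ is nef, $F\cdot D_0>0$, and $F$ is orthogonal to every other boundary component. Also $L_{\lambda_*}\cdot F=0$. It suffices to approximate $F$ by positive multiples of classes of proper transforms of well-placed curves, for then $\omega(C)/\nu(C)\to\lambda_*$.

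{\em Step 2. Reduction to two interior blowups.}
Every curve contracted in Step 1 meets $D_0$ at its stage. So each positive-dimensional fiber of $Y\to Y_*$ is connected and meets the boundary. If such a fiber contains a non-boundary curve, then it contains one which meets the boundary. This is a $(-1)$-curve by Lemma \ref{negative}, and we blow it down. Repeating, we reach a Looijenga pair on which the only curves exceptional over $Y_*$ are the boundary components other than $D_0$.

In the fibered case these components form a chain inside one fiber. That fiber has one more component, which is again a $(-1)$-curve by Lemma \ref{negative}. We blow it down too.

In both cases we get a sequence of interior blowdowns $Y\to Y^\flat$ such that $F$ is pulled back from $Y^\flat$. The Picard number of $Y^\flat$ equals the number $n$ of its boundary components. After corner blowups, which we also perform on $Y$, the pair $Y^\flat$ is obtained from a toric pair $\bar Y$ by interior blowups \cite[Prop.~1.3]{ghk}. A toric surface with $n$ boundary components has Picard number $n-2$, so there are exactly two of these blowups.

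{\em Step 3. The class $F$.}
Let $e_1,e_2$ be the two exceptional classes. Let $v_1,v_2\in\Z^2$ be the primitive vectors of the toric divisors on which the blowups take place, and let $v_0$ be that of $D_0$. Put $k_i=F\cdot e_i\ge0$ and $k_0=F\cdot D_0>0$. The pushforward of $F$ to $\bar Y$ is nef, and its polygon has edges dual to $k_0v_0$, $k_1v_1$ and $k_2v_2$. Therefore, with $d=|\det(v_1,v_2)|$,
\[
k_0v_0+k_1v_1+k_2v_2=0,\qquad 0\le F^2=dk_1k_2-k_1^2-k_2^2 .
\]
As $(k_1,k_2)\neq(0,0)$ is rational, either $d=2$ and $k_1=k_2$, or $d\ge3$ and the inequality is strict.

We claim that there are pairs $(l_1,l_2)$ as in Lemma \ref{poly} such that $v=l_1v_1+l_2v_2$ is primitive, and $l_2/l_1$ tends to $k_2/k_1$ without equalling it. Choose a basis with $v_1=(1,0)$ and $v_2=(c,d)$, where $c$ is prime to $d$. If $d=2$, the vector $v$ is primitive for every pair $(l,l+1)$. If $d\ge3$, note that $v_1,v_2$ span the lattice of vectors $(i,j)$ with $d\mid j$. This lattice contains primitive vectors of $\Z^2$ in a dense set of directions: take $j=\pm d^{\,r}$ and $i$ prime to $d$. This proves the claim.

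{\em Step 4. The curves.}
Let $n_i$ be a primitive character vanishing on $v_i$. After translating by the torus, the $i$th blown up point is given by $n_i=1$. Take $f,g$ from Lemma \ref{poly} and consider the curve $z\mapsto f(z)^{v_1}g(z)^{v_2}$ in $\bar Y$. On it we have $n_1=g^{\pm d}$ and $n_2=f^{\pm d}$. So the divisibility conditions say that its lift to $Y^\flat$ misses the boundary for all $z\in\C$. At $z=\infty$ its vector of orders is $-v$. This vector is primitive, so the parametrization is birational. It is also close in direction to $v_0$, so the curve passes through one of the two boundary nodes on $D_0$.

The map $Y\to Y^\flat$ is an isomorphism near this curve, and the image of the curve in $X$ is well-placed. Its intersection numbers with $e_1$, $e_2$ and the boundary components, multiplied by $k_1/l_1$, converge to those of $F$. These classes span $H_2(Y^\flat;\R)$, so we have the required approximation. \qed

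\section{Holomorphic curves in the product.}\label{product}

The next proposition is due to McDuff and Siegel \cite{super} when $M\times\C^N$ is semipositive, for instance when $N=1$. Our targets are not monotone, so we must remove this assumption.

\begin{proposition}\label{obstruction}
If a closed symplectic four-manifold $(M,\omega)$ contains a $(p,q)$-curve in class $A$, then $c^N_M(a)\ge\min(p,qa)/\omega(A)$ for all $N\ge1$.
\end{proposition}

Fix a Darboux chart with coordinates $(x,y)$ at a point $o\in M$, and use tame almost complex structures which are standard near $o$. Let $\mathcal M(J)$ be the space of $J$-holomorphic spheres in class $A$ with a marked point at which $x$ and $y$ vanish to orders at least $p$ and $q$. We use two results.

\begin{itemize}
\item For generic $J$ on $M$, the space $\mathcal M(J)$ is finite and regular, and its signed count is positive when a $(p,q)$-curve in class $A$ exists \cite[Thms.~B and E]{super}.
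\item Genus zero Gromov--Witten invariants are defined for all closed symplectic manifolds, and are invariant under deformation of the symplectic form. They vanish if there are no stable maps, and they equal the signed count if all stable maps are regular embedded or simple spheres \cite{fo,hs}.
\end{itemize}

We also need an elementary observation. If $(p_l,q_l)$ are finitely many pairs of positive integers, then
\begin{equation}\label{hidden}
\sum_l\min\Big(\frac{p_l}p,\frac{q_l}q\Big)\ge1\quad\Longrightarrow\quad\sum_l(p_l+q_l)\ge p+q .
\end{equation}
Since $p$ and $q$ are coprime, equality on the right forces the collection to be the single pair $(p,q)$.

\begin{proof}[Proof of Proposition \ref{obstruction}]
Suppose that $\lambda E(1,a)\times\C^N$ embeds, and that $s=\lambda\min(p,qa)>\omega(A)$. Then $E(s/p,s/q,s,\dots,s)$ embeds in $\hat M=M\times T^{2N}$ for a large torus $T^{2N}$. Use coordinates $(x,y,z_1,\dots,z_N)$ at $\hat o=(o,0)$, and define $\mathcal M(J)$ in $\hat M$ by requiring also that the $z_i$ vanish at the marked point.

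{\em Step 1. Structures close to a product.}
Let $J_0$ be the product of a generic structure on $M$ with the standard one on $T^{2N}$. All $J_0$-spheres lie in slices $M\times\{{\rm pt}\}$. By genericity every nonconstant one has $c_1\ge1$. It has $c_1\ge p'+q'$ if it passes through $\hat o$ with orders $(p',q')$ in $(x,y)$. Both statements hold for simple curves by a dimension count, and are inherited by covers. The space $\mathcal M(J_0)$ equals the four-dimensional one. It is regular with the same signs, because $\bar\partial$ is a complex linear isomorphism on $\C^N$-valued functions vanishing at the marked point.

Let $J_i\to J_0$, and consider a Gromov limit of curves in $\mathcal M(J_i)$. Suppose that the marked point lies on a constant component. Then at least two nonconstant components are attached to the maximal constant subtree containing it. Their orders $(p_l,q_l)$ satisfy the hypothesis of \eqref{hidden}. This follows from the argument principle applied to $x^q-\epsilon y^p$ for generic $\epsilon$, as in \cite[Prop.~C]{super}. It gives $c_1(A)>p+q$, which is false. So the marked point lies on a nonconstant component, which has $c_1\ge p+q$, and there are no other components.

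Hence for $J$ near $J_0$ the space $\mathcal M(J)$ is regular, with positive count. By Gromov compactness, every nonconstant $J$-sphere of area at most $\omega(A)$ has $c_1\ge1$. Fix a generic such $J$, standard near $\hat o$. Suppose that a simple $J$-sphere has $k\ge1$ branches at $\hat o$, with orders $(p_l,q_l)$. Transversality for jet conditions \cite[\S6]{cm}, \cite[\S3]{super} shows that its index
\[
2\Big(c_1-\sum_l(p_l+q_l)-(k-1)(N-1)\Big)
\]
is nonnegative. As $N\ge1$, we get
\begin{equation}\label{chern}
c_1\ge\sum_l(p_l+q_l).
\end{equation}

{\em Step 2. A nonzero invariant.}
Blow up $\hat o$ with weights $w=(p,q,1,\dots,1)$, and let $Z$ be a projective toric resolution which does not change the smooth locus. Let $Z_w$ be the exceptional divisor corresponding to $w$. Let $\tilde A$ be the lift of $A$ which has intersection number $1$ with $Z_w$ and $0$ with the other exceptional divisors. The structure $J$ lifts to $Z$, where it is tamed by a small blowup form.

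The cone spanned by $w$ and the last $N$ coordinate vectors is smooth, so it is not subdivided. Hence a curve in $\mathcal M(J)$ lifts to a curve in class $\tilde A$ which is transverse to $Z_w$. Variations of the lift which keep the marked point on $Z_w$ correspond exactly to variations of the curve which vanish to orders $w$ there. So the lift is regular, with the same sign.

We claim that there are no other stable maps in class $\tilde A$. The ideal $(x^q,y^p,z_1^{pq},\dots,z_N^{pq})$ pulls back to the ideal of a divisor $Z'$. We have $Z'\cdot\tilde A=pq$, and $Z'$ is nonpositive on curves in the exceptional locus. Given a stable map, project its other components to $\hat M$. List the branches at $\hat o$ of the underlying simple curves, repeated according to covering degree. Intersecting with $Z'$ gives
\[
\sum_l\min(qp_l,pq_l)\ge pq .
\]
Now compare \eqref{hidden} and \eqref{chern} with $c_1(A)=p+q$, and recall that components missing $\hat o$ have $c_1\ge1$. We find that there is one such component, that it is simple, and that it lies in $\mathcal M(J)$. Its lift already has class $\tilde A$, so there are no further components. Thus the Gromov--Witten invariant of $\tilde A$ is nonzero.

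{\em Step 3. Area.}
Choose $s'$ with $\omega(A)<s'<s$. The moment image of the embedded ellipsoid is $\{w\cdot\mu\le s\}$. Cut it symplectically along $w\cdot\mu=s'$, and resolve by small further cuts. This gives a symplectic form on $Z$. Shrinking the ellipsoid and moving it to $\hat o$ deforms this form to a small blowup form. But $\tilde A$ now has area $\omega(A)-s'<0$, so its invariant vanishes. This is a contradiction.
\end{proof}

\section{Folding along an anticanonical curve.}\label{folding}

We return to the setting of Theorem \ref{kahler}. This section proves the following.

\begin{proposition}\label{fold}
Let $a\ge1$ be rational and let $\lambda>0$. Suppose that $G$ is an effective $\R$-divisor such that
\begin{enumerate}
\item[(i)] $[\omega]-[G]$ is a K\"ahler class;
\item[(ii)] $\nu(G)>\lambda a$;
\item[(iii)] $\omega(C)>\lambda\nu(C)$ for each component $C\ne D$ of $G$.
\end{enumerate}
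Then $\lambda E(1,a)\times\C$ embeds symplectically in $(X\setminus D_\infty)\times\C$.
\end{proposition}

The point is that (iii) is not required for $C=D$.

\subsection{Preliminaries}

We put $dd^c=\frac i{2\pi}\partial\bar\partial$ and $|z|^2=|x|^2+|y|^2$. The arguments of $x$ and $y$ are $\theta_1,\theta_2\in\R/\Z$. We write $\Max$ for a regularized maximum, equal to the maximum when its arguments differ by at least $1$. If $\alpha+dd^cf_1$ and $\alpha+dd^cf_2$ are positive, then so is $\alpha+dd^c\Max(f_1,f_2)$.

Add to $G$ small multiples of $D$, of $D_\infty$, and of a curve of large degree which passes through $o$ transversally to both branches. Then (i)--(iii) still hold. Let $t>0$ be the coefficient of $D$ in $G$.

Let $G'$ be the negative part of the Zariski decomposition of $G-tD$, plus a small multiple of $D_\infty$. Then $[\omega]-t[D]-[G']$ is K\"ahler. Also $o\notin\supp G'$, since by adjunction a negative curve other than $D$ has intersection number at most $1$ with $D$. By the $\partial\bar\partial$-lemma there are K\"ahler forms $\eta,\eta'$ and functions $\varphi,\varphi'$ with logarithmic poles such that, as currents,
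\[
\omega+dd^c\varphi=[G]+\eta,\qquad \omega+dd^c\varphi'=t[D]+[G']+\eta' .
\]

We may assume that near $o$
\begin{equation}\label{standard}
\omega=\eta=dd^c|z|^2,\qquad\varphi'=t\log|xy|^2 .
\end{equation}
To see this, first multiply $x$ by a holomorphic unit, so that $k=\varphi'-t\log|xy|^2$ is $O(|z|^2)$. A strictly plurisubharmonic function which is $O(|z|^2)$ can be changed near $o$ to equal $|z|^2$, by using a cutoff which varies slowly in $\log|z|$. Do this to such a potential $h$ of $\omega$, to the potential $h+k$ of $\eta'$, and to a potential of $\eta$. Adjust $\varphi$ and $\varphi'$ accordingly. By Moser's theorem this does not change $(X\setminus D_\infty,\omega)$ up to symplectomorphism.

Let $u=\log|x|^2-u_0$. We take $u_0$ so negative that the annulus $\{y=0,\ |u|\le2\}\subset D$ lies where \eqref{standard} holds, and meets no other component of $G$ or $G'$. Its core circle is $\gamma=\{y=0,\ u=0\}$. For small $\rho>0$ define
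\[
S=\{|u|\le1,\ |y|\le\rho\},\qquad S^+=\{|u|<2,\ |y|<2\rho\}.
\]
We call $S\cap\{|y|=\rho\}$ the {\em roof}, and the solid tori $S\cap\{u={\rm const}\}$ the {\em slices}.

The function $\varphi-\varphi'$ is bounded near the annulus. It tends to $-\infty$ at $o$, because $G$ has a second component through $o$. So for a large constant $R_1$, the function $\varphi''=\Max(\varphi,\varphi'-R_1)$ equals $\varphi$ near the annulus. It equals $\varphi'-R_1$ on a polydisk $P=\{|x|^2,|y|^2\le\epsilon\}$ disjoint from the annulus. For a large constant $R$, to be fixed last, put
\[
\varphi_0=\Max(\varphi'',-R),\qquad\omega_0=\omega+dd^c\varphi_0 .
\]
This is a smooth K\"ahler form. As $\varphi_0$ is constant near $D_\infty$, Moser's theorem identifies $(X\setminus D_\infty,\omega_0)$ with $(X\setminus D_\infty,\omega)$.

\subsection{A flow with unbounded flux}

\begin{lemma}\label{belt}
If $\rho$ is small, then for all large $R$ there are an open set $U$ with $S^+\subset U\subset X\setminus D_\infty$ and a closed $1$-form $\theta$ on $U$, such that $\int_\gamma\theta\ne0$ and the vector field $\omega_0$-dual to $\theta$ is complete on $U$.
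\end{lemma}

\begin{proof}
We construct a compact disk bundle $T$ over an annulus $S^1\times[-\delta,\delta]$, which runs once around $D$ through the node. Let $v$ be the coordinate on $[-\delta,\delta]$. Near the boundary circle bundle $\partial'T$ there will be a function $I$ which Poisson commutes with $v$ and has $\partial'T$ as a regular level set.

{\em Step 1. Along $D$.}
Choose an embedded arc in $D$ which starts on the positive real $x$-axis at $|x|^2=\epsilon/4$ and ends on the positive real $y$-axis at $|y|^2=\epsilon/4$. We ask that it meet $P$ only in two radial segments, cross $\gamma$ once transversally, and avoid the other components of $G$ and $G'$. Near the arc, $\xi=\omega+dd^c\varphi''-t[D]$ is a smooth K\"ahler form, and it is standard in $P$.

By the symplectic neighborhood theorem, $\xi$ is a product form on a neighborhood $T_1=\{|v|\le\delta,\ |w|^2\le r\}$ of the arc. Here $v$ is a coordinate on $D$ transverse to the arc, and $w$ is a normal coordinate. We take $r<\epsilon/8$ and $T_1$ disjoint from $D_\infty$. We can arrange that in $P$ we have $(v,|w|)=(\theta_1,|y|)$ at the first end and $(v,|w|)=(-\theta_2,|x|)$ at the second. Put $I=t+|w|^2$.

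The set $\{|w|^2=r\}\subset T_1$ is compact and disjoint from $D$. So it misses $S^+$ when $\rho$ is small, and $\omega_0=\xi$ near it when $R$ is large.

{\em Step 2. Through the node.}
This step is a version of Symington's nodal trade \cite{sym}. On $P$ we have $\omega_0=dd^c(|z|^2+\chi(\log|xy|^2))$, where $\chi$ is convex and its slope increases from $0$ to $t$. This form is toric, with moment map
\[
(\mu_1,\mu_2)=(|x|^2+\chi',\ |y|^2+\chi').
\]
Let $H=\mu_1-\mu_2$. For large $R$, the moment image contains the part of the quadrant where $|H|\le\epsilon/2$ and $\min(\mu_1,\mu_2)<t+\epsilon/2$. The reduced spaces of this region under the circle action generated by $H$ are open disks of area $t+\epsilon/2$. The action is free except at $o$, which is the center of the disk at level $H=0$.

Let $\Delta$ be a closed disk of area $t+r$. Choose a smooth family of symplectic embeddings of $\Delta$ into the reduced spaces at levels $s\in[-\epsilon/2,\epsilon/2]$. We take them to avoid the center for $s$ near $0$, and to be the standard inclusion for $|s|\ge\epsilon/8$. Lift this family to an equivariant embedding of $[-\epsilon/2,\epsilon/2]\times\R/\Z\times\Delta$, with coordinates $(s,v,w)$. We ask that $v=\theta_1$ for $s\ge\epsilon/8$ and $v=-\theta_2$ for $s\le-\epsilon/8$.

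The pullback of $\omega_0$ differs from the product form by $ds\wedge\alpha_s$, where $\alpha_s$ is a closed $1$-form on $\Delta$ that vanishes for $|s|\ge\epsilon/8$. Shifting $v$ by a primitive of $\alpha_s$ makes the embedding symplectic. Let $T_2$ be the image of $\{|v|\le\delta\}$, and let $I$ be the area coordinate on $\Delta$.

For large $R$, the part of $T_2$ with $s\ge\epsilon/8$ is given by $|\theta_1|\le\delta$ and $|y|^2\le r$, and $I=t+|y|^2$ near $|y|^2=r$. The other end is similar. So $T=T_1\cup T_2$ has the stated properties.

{\em Step 3. The form.}
Let $U=X\setminus(D_\infty\cup\partial'T)$. Let $\kappa(v)$ equal $0$ near $-\delta$ and $1$ near $\delta$. Put $\theta=d(\kappa(v))$ on $T$, and $\theta=0$ elsewhere. Then $\int_\gamma\theta=\pm1$. The flow is supported in $T$ and preserves $I$ near $\partial'T$, so it is complete.
\end{proof}

\subsection{Lengthening the curve}

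Fix $\rho$ as in Lemma \ref{belt}. Let $\ell(u)$ be a nondecreasing function which is locally constant for $|u|\ge3/4$ and has $\ell'>0$ on $[-1/2,1/2]$. Put $\beta=\ell'(u)\,du\wedge d\theta_1$ on $S$, and $\beta=0$ outside $S$. Away from the roof, this is a smooth closed semipositive $(1,1)$-form. Define
\[
W=X\setminus\big(D_\infty\cup\text{roof}\cup\text{the slice }\{u=0\}\big).
\]
Choose a positive integer $n$ with $na\in\Z$, and let $\Lambda=\frac1n\log(|x|^{2n}+|y|^{2na})$.

\begin{lemma}\label{inner}
For a suitable $\ell$, there is a function $\psi$ on a neighborhood $V$ of $\supp G$, smooth away from $o$, such that $\omega+\beta+dd^c\psi>0$ on $V\setminus\{o\}$. It equals $\lambda\Lambda$ near $o$, and vanishes near $D_\infty$ and near $\gamma$.
\end{lemma}

\begin{proof}
Let $\kappa$ be a cutoff equal to $1$ near $o$. We take its support to miss $S$, the other singular points of $\supp G$, and the components of $G$ not through $o$. Put $\alpha=\omega+\beta+dd^c(\kappa\lambda\Lambda)$ away from $o$. This form is positive near each singular point of $\supp G$, near $\gamma$, and near each component not through $o$.

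Let $C$ be a component through $o$. On the normalization of $C$ the form $\alpha$ extends smoothly, and its integral is
\[
\omega(C)+\int_C\beta-\lambda\nu(C).
\]
This is positive by (iii) if $C\ne D$. For $C=D$ it is positive once $\ell'$ is large.

Call a point of the normalization {\em special} if it lies over a singular point of $\supp G$. We can solve
\[
\alpha+dd^ck_C=\sigma+\epsilon'\sum_{p\text{ special}}\delta_p
\]
with $\epsilon'>0$ small and $\sigma$ an area form. Then $k_C\to-\infty$ at the special points. Replace $k_C$ by $\Max(k_C+c,0)$ with $c$ large. Now $k_C$ vanishes near the special points, and $\alpha+dd^ck_C$ is positive along $C$ away from them. For $C=D$, we also multiply $k_D$ by a cutoff which vanishes near $\gamma$ and differs from $1$ only where $|u|\le1/4$. Increasing $\ell'$ on $[-1/2,1/2]$ restores positivity.

Extend the $k_C$ to a smooth function $k$ on $X$ which vanishes near the singular points of $\supp G$, near $\gamma$, and near the components not through $o$. Then $\alpha+dd^ck$ is positive near these sets, and is positive on the tangent lines of $\supp G$ elsewhere. Add to $k$ a large multiple of the squared distance to $\supp G$, cut off near the same sets. Along $\supp G$ this adds a semipositive form, which is positive in the normal direction wherever that is needed. Finally put $\psi=\kappa\lambda\Lambda+k$.
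\end{proof}

\begin{lemma}\label{ellipsoid}
For large $R$, the ellipsoid $\lambda E(1,a)$ embeds in $(W,\omega_0+\beta)$.
\end{lemma}

\begin{proof}
Shrink $V$ so that $\psi$ is defined near $\overline V$, the roof misses $\overline V$, and $\psi$ vanishes on the part of $V$ near the slice $\{u=0\}$. For large $R$, the function
\[
\varphi_1=\Max(\varphi,\psi-R)\ \text{ on }V,\qquad\varphi_1=\varphi\ \text{ outside }V
\]
is smooth away from $o$, and $\omega+\beta+dd^c\varphi_1>0$ on $W\setminus\{o\}$. Near $o$ we have $\varphi\le\frac{\nu(G)}a\Lambda+O(1)$. So (ii) gives $\varphi_1=\lambda\Lambda-R$ near $o$.

In this neighborhood replace $\lambda\Lambda$ by $\Max(\lambda\Lambda,-R')$, with $R'$ very large, and call the resulting smooth function $\varphi_2$. The form $\omega+\beta+dd^c\varphi_2$ is K\"ahler on $W$. It is toric on a neighborhood $\{\Lambda\le{\rm const}\}$ of $o$, and has potential $|z|^2+\lambda\Lambda$ near the boundary of this neighborhood. On that boundary the moment map satisfies
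\[
\mu_1+\mu_2/a=\lambda+|x|^2+|y|^2/a>\lambda .
\]
Hence the neighborhood contains a copy of $\lambda E(1,a)$.

It remains to compare $\varphi_2$ with $\varphi_0$. Near the roof both equal $\varphi$. Near the slice $\{u=0\}$ both equal $\Max(\varphi,-R)$. Near $D_\infty$ both equal $-R$. Thus $\varphi_2-\varphi_0$ has compact support in $W$. Moser's theorem, applied to the linear path of K\"ahler forms, finishes the proof.
\end{proof}

\subsection{Separating the sheets}

The next lemma is the lifting step of symplectic folding \cite{guth,hind}, in the form that we need.

\begin{lemma}\label{lift}
Let $W$ and $W'$ be symplectic manifolds, and let $f:W\to\R$ have a complete Hamiltonian flow. Suppose that $\iota_p:\{|f-p|<\delta\}\to W'$, for $p\in\R$, is a smooth family of symplectic embeddings. Suppose also that $\iota_p^*(i_{\partial_p\iota_p}\omega_{W'})=dh_p$ for a smooth family of functions $h_p$. Then $W\times\C$ embeds symplectically in $W'\times\C$.
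\end{lemma}

\begin{proof}
Identify the first factor $\C$ symplectically with the strip $\{|p|<\delta\}\subset(\R^2,dp\wedge dq)$. With the appropriate sign, the time one flow of $\pm qf$ adds $f(m)$ to $p$. So it carries $W\times\C$ into $\{(m,p,q)\mid |p-f(m)|<\delta\}$. On this set the map
\[
(m,p,q)\mapsto(\iota_p(m),\ p,\ q-h_p(m))
\]
is injective. It is symplectic, because the terms $dp\wedge dh_p$ coming from the two factors cancel.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fold}]
By Lemma \ref{ellipsoid}, it suffices to apply Lemma \ref{lift} to $(W,\omega_0+\beta)$ and $W'=(X\setminus D_\infty,\omega_0)$.

Let $f=0$ outside $S$. On $S\cap W$ let $f$ be a function of $u$ which vanishes near $u=\pm1$, is nondecreasing on each side of $u=0$, and satisfies
\[
f=u+1\ \text{ on }[-\tfrac78,0),\qquad f=u-1\ \text{ on }(0,\tfrac78].
\]
The flow of $f$ preserves $u$. Near the roof $\omega_0+\beta=dd^c|z|^2+\beta$ is a product form, so there the flow also preserves $|y|$. It is therefore complete on $W$. Note that $\beta=0$ where $|f|\le1/4$.

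Let $\delta$ be small. For $|p|\le1/5$, let $\iota_p$ be the inclusion. For $1/6\le|p|<1+\delta$, the set $\{|f-p|<\delta\}$ lies in a thin neighborhood of the slice $u=u_p$, where $u_p=p-\operatorname{sign}p$. Extend $\beta$ to $S^+$ by the same formula. It has the primitive $(\ell(u)-\ell(u_p))\,d\theta_1$, which vanishes along this slice. Moser's method then gives an embedding $j_p$ of the neighborhood into $S^+$, with $j_p^*\omega_0=\omega_0+\beta$. It depends smoothly on $p$, and it is the identity for $|p|\le1/5$. By compactness, one $\delta$ works for all $p$.

Let $\Phi^c$ be the time $c$ flow from Lemma \ref{belt}, and put $\iota_p=\Phi^{c(p)}\circ j_p$. Then
\[
\iota_p^*(i_{\partial_p\iota_p}\omega_0)=c'(p)\,j_p^*\theta+j_p^*(i_{\partial_pj_p}\omega_0).
\]
This is a closed $1$-form on a thickened solid torus, and $j_p^*\theta$ has a nonzero period there. So we can choose $c(p)$, vanishing for $|p|\le1/5$, to make the form exact for all $p$. Normalizing the primitives at a point of the core circle makes them smooth in $p$, and zero for $|p|\le1/5$. Lemma \ref{lift} now applies.
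\end{proof}

\section{Proof of Theorem \ref{main}.}\label{proofs}

\begin{proof}[Proof of Theorem \ref{kahler}]
Write $w(a)$ for the supremum over well-placed curves, and $w'(a)$ for the last expression in the theorem. For $a\le a'$, each of the four functions in the statement, and each of the two terms in $w'$, changes by a factor of at most $a'/a$ between $a$ and $a'$. So they are all continuous, and we may assume that $a$ is rational and not a square. Propositions \ref{obstruction} and \ref{enough} give
\[
c^N_{X\setminus D_\infty}(a)\ge c^N_X(a)\ge w(a)\ge w'(a).
\]

Now let $\lambda<1/w'(a)$. Then $\lambda a<\hat\nu(a)$, so there is an effective $G_0$ in class $[\omega]$ with $\nu(G_0)>\lambda a$. For small $\epsilon$, the divisor $G=(1-\epsilon)G_0$ satisfies (i) and (ii) of Proposition \ref{fold}.

To check (iii), let $C\ne D$ be an irreducible curve through $o$, with proper transform $\tilde C\subset Y$. If $\tilde C^2<0$, then $C$ is unicuspidal by Lemma \ref{negative}, and (iii) follows from $\lambda w'(a)<1$. If $\tilde C^2\ge0$, then $\tilde C$ is nef. As $L_\lambda$ is big, $\omega(C)-\lambda\nu(C)=L_\lambda\cdot\tilde C>0$. So Proposition \ref{fold} applies. Taking the product with $\C^{N-1}$ gives $c^N_{X\setminus D_\infty}(a)\le1/\lambda$.
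\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{obstruction} bounds $c^N_M$ from below by the supremum over $(p,q)$-curves. Well-placed curves perturb to $(p,q)$-curves. So it is enough to realize $M$ as a surface $X$ to which Theorem \ref{kahler} applies.

We use the following facts about rational four-manifolds \cite{liliu,mcduff,salamon}. Every symplectic form is diffeomorphic to one with the standard canonical class, and such a form is positive on the line class and on all exceptional classes. Cohomologous symplectic forms are diffeomorphic.

If $M=S^2\times S^2$, take $X=\C P^1\times\C P^1$ with a product form, and let $D$ be an irreducible nodal curve of bidegree $(2,2)$. Taking for $D_\infty$ one line from each ruling, not through $o$, gives the statement about polydisks.

Otherwise let $X$ be the blowup of $\C P^2$ at very general smooth points of a nodal cubic, and let $D$ be the proper transform of the cubic. Then no nonzero class in $\operatorname{Pic}X$ restricts trivially to $D$. So every irreducible curve $C\ne D$ meets $D$. By adjunction, either $C$ is exceptional or $C^2\ge0$. The class $[\omega]$ is positive on $C$ in the first case, and also in the second by the Hodge index theorem. It is positive on $D$ by hypothesis, and it has positive square. By the Nakai--Moishezon criterion for real classes \cite{cp} it is K\"ahler. Thus $M$ is symplectomorphic to $X$ with a K\"ahler form.
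\end{proof}

\begin{proof}[Proof of Corollary \ref{explicit}]
By continuity we may take $a$ rational. On $Y_0$, proper transforms satisfy
\[
\tilde C_1\cdot\tilde C_2=C_1\cdot C_2-\nu(C_1)\nu(C_2)/a .
\]

(a) We have $\nu(D)=a+1$ and $D'^2=c_1^2-(a+1)^2/a\le0$. So $D'$ is not big, and $\hat\nu(a)=a+1$. For a well-placed curve,
\[
\frac{\nu(C)}{\omega(C)}=\frac{\min(p,qa)}{p+q}\le \frac a{a+1}.
\]
Now apply Theorem \ref{kahler}.

(b) Let $F_1,F_2$ be the rulings of $\C P^1\times\C P^1$, of areas $1$ and $b$. The linear system $|kF_1+F_2|$ has dimension $2k+1$. So it contains a curve $\Gamma$ which meets the branch $\{x=0\}$ of $D$ at $o$ to order at least $2k+1$. Write $\Gamma$ as the sum of an irreducible curve in class $jF_1+F_2$ and $k-j$ curves in class $F_1$. A curve through $o$ also meets the other branch. So these components contribute at most $(2j+1)+(k-j)$ to the order, which forces $j=k$. Thus $\Gamma$ is well-placed with orders $(2k+1,1)$, and we have $\nu(\Gamma)=m$ and $\omega(\Gamma)=k+b$.

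The divisor
\[
G_0=\frac{k-b}{2(k-1)}\,D+\frac{b-1}{k-1}\,\Gamma
\]
is effective and lies in the class $[\omega]=bF_1+F_2$. The two terms in the asserted formula are $\nu(\Gamma)/\omega(\Gamma)$ and $a/\nu(G_0)$. Proposition \ref{fold}, applied to $(1-\epsilon)G_0$, gives the upper bound.

For the lower bound we need $\hat\nu(a)=\nu(G_0)$. This holds if $D'$ and $\tilde\Gamma$ span a negative definite lattice, since then the proper transform of $G_0$ is not big. We have $-D'^2>a-6$. If $a=2k+e$ with $\frac12\le e\le1$, then
\[
-D'^2>\tfrac12,\qquad-\tilde\Gamma^2=e,\qquad D'\cdot\tilde\Gamma=1-e .
\]
If $2k+1\le a\le2k+2$, then
\[
-D'^2>1,\qquad-\tilde\Gamma^2\ge1/a,\qquad0\le D'\cdot\tilde\Gamma\le1/a .
\]
In both cases the determinant is positive, as required.

(c) Let $X$ be the minimal resolution of the toric surface whose polygon has vertices $(0,0)$, $(2,0)$ and $(0,3)$. Let $D_\infty$ be the complement of the chart $\C^2$ at the vertex $(0,0)$. The closure of $\{z_1z_2+z_1^2+z_2^3=0\}$ is an irreducible anticanonical curve $D$, with a node at the origin. There is an effective divisor $Z$, supported on the $(-2)$-curves, such that $c_1-\delta Z$ is K\"ahler for all small $\delta>0$. With a toric form in this class, $X\setminus D_\infty$ is symplectomorphic to a subset of $E(2,3)$.

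Apply Proposition \ref{fold} with $G=(1-\epsilon)D$ and $\delta\ll\epsilon$. This gives $c^N_{E(2,3)}(a)\le a/(a+1)$. The upper bound follows, because $\min(\frac b3,\frac12)E(2,3)\subset E(1,b)$.

For the lower bound, $E(1,b)$ lies in $E(b,b)$. It also lies in $E(1,2)$, which embeds in $(1+\epsilon)P(1,1)$ for every $\epsilon>0$ \cite{fm}. Now apply (a) to $\C P^2$ and to $S^2\times S^2$, noting that $(a+1)^2/a\ge9$ when $a\ge\tau^4$.
\end{proof}

\end{document}
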